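# Malnormal subgroups of hyperbolic groups need not be quasiconvex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free hyperbolic group with a malnormal free subgroup of finite rank that is not quasiconvex. This answers a question of Swarup in the negative. A simpler form of the construction gives free subgroups of small cancellation groups with undecidable membership problem, and with distortion $2^{f(n)}$ for every superadditive, superlinear space function $f$.

## 1. Introduction

A finitely generated subgroup $H$ of a hyperbolic group $G$ is quasiconvex exactly when it is undistorted. Gitik, Mitra, Rips and Sageev [GMRS] proved that a quasiconvex subgroup has *finite height*: for some $n$, the group $\bigcap_{i=1}^n g_iHg_i^{-1}$ is finite whenever the cosets $g_iH$ are distinct.

Swarup asked whether the converse holds for finitely presented $H$ [Be, Q 1.8]. The question has remained open even when $H$ is *malnormal*, meaning that $H\cap gHg^{-1}=1$ for all $g\notin H$; see [DMT] for a recent statement. Mitra [M2] answered it positively for edge groups of certain splittings. Kapovich [K1] disproved a stronger conjecture, which assumed only that $H$ has finite index in its virtual normaliser. Dani and Riley [DR1] point out that their distorted free subgroups have infinite height.

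**Theorem A.** *There is a torsion-free hyperbolic group $G$ with a malnormal subgroup that is free of finite rank and is not quasiconvex. Moreover, $G$ is virtually special and acts geometrically on a two-dimensional CAT(−1) complex.*

**Corollary B.** *Every non-elementary torsion-free hyperbolic group is a malnormal, non-quasiconvex subgroup of some torsion-free hyperbolic group.*

The method also addresses Mitra's question [M1] of which distortion functions occur for hyperbolic subgroups of hyperbolic groups. Free subgroups were known with distortion $\exp^k(n^{p/q})$ [DR1] and with Ackermannian distortion [BDR]. Dani and Riley [DR2] realised $2^{T(n)^3}$ for time functions $T$ with $T^3$ superadditive. Their subgroups, like Rips's examples with undecidable membership problem [R], are not finitely presentable. Kazachkov [Kaz] found free subgroups with undecidable membership problem in non-hyperbolic right-angled Artin groups.

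Write $f\preceq g$ if $f(n)\le Kg(Kn+K)+Kn+K$ for some $K$, and $f\simeq g$ if also $g\preceq f$. For a deterministic Turing machine, let $\mathrm{sp}(n)$ be the larger of $n$ and the greatest space used on a halting input of length at most $n$.

**Theorem C.** *For every deterministic Turing machine there are a finitely presented $C'(1/6)$ group $Q$ and a free subgroup $H$ of finite rank such that $\log\mathrm{Dist}_H^Q\simeq \mathrm{sp}$ and the halting problem of the machine reduces to membership in $H$. If $\mathrm{sp}\simeq f$, where $f$ is superadditive and $f(n)/n\to\infty$, then $\mathrm{Dist}_H^Q\simeq 2^f$.*

Thus a free subgroup of a hyperbolic group can have undecidable membership problem. The possible distortions include $2^{n\log n}$, $2^{n^\beta}$ for algebraic $\beta>1$, and the functions $2^{T^3}$ above, since nondeterministic time can be computed in proportional space.

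**Outline.** We build an infinite complex that collapses to a finite graph and whose universal cover is convex in the Cayley complex of a small cancellation group $Q$. Its fundamental group $H$ is free. As in the Rips construction, the same loops recur at infinitely many places. This makes $H$ distorted, but also gives it infinite height in $Q$.

To tell these loops apart, we colour the walls of the complex and lift $H$ to a hyperbolic group $G\to Q$ that remembers the colours. One random colouring is only good for a finite region. So the complex grows in stages, and each stage runs a Turing machine that computes a colouring for the next, larger stage.

Self-reproduction of this kind is familiar from fixed-point tilings [DRS], and random labellings from work of Gromov and Osajda [Osa]. Section 2 is a version of Wise's "no missing shells" condition. Lemma 5.2 is in the spirit of Otto's acyclic groups [Ot].

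## 2. Saturated graphs

Call a finite presentation $Q=\langle\mathcal E\mid\mathcal R\rangle$ *sparse* if every relator has length at least 1000 and the vertex link of the presentation complex has girth at least 5. Two consecutive letters then determine a relator and a position in it. So the presentation is $C'(1/100)$, and $Q$ is torsion-free and hyperbolic. By Greendlinger's lemma [LS, V.4], a nonempty reduced word that is trivial in $Q$ contains more than 97% of a relator. Relators are read cyclically, in either direction.

Let $X$ be the Cayley complex and $L$ the greatest relator length. Distances and convexity refer to the 1-skeleton.

A labelled graph is *folded* if no two edges with the same label share an origin or share a terminus. A folded $\mathcal E$-labelled graph $\Gamma$ is *saturated* if every path reading at least a fifth of a relator extends to a closed path reading that relator. Let $\bar\Gamma$ be obtained by attaching a 2-cell along each such closed path.

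**Lemma 2.1.** *Let $p$ be a path in a saturated graph $\Gamma$, and let $w$ be a geodesic word equal in $Q$ to its label. Then $p$ is homotopic in $\bar\Gamma$, relative to its endpoints, to a path labelled $w$.*

*Hence, for connected $\Gamma$, the map $\pi_1\bar\Gamma\to Q$ is injective, and the 1-skeleton of the universal cover embeds in $X$ as a convex saturated subgraph.*

*Proof.* Induct on $|w|$. If the first letter of $w$ labels an edge $e$ at the start of $p$, apply induction to $e^{-1}p$.

Otherwise take $p$ shortest in its homotopy class. Then the word $w^{-1}p$ is reduced. If it is nonempty, it contains 97% of a relator, with at most half the relator in $w^{-1}$. By saturation the corresponding cell lies in $\bar\Gamma$. This cell either shortens $p$ or supplies the excluded edge $e$. So $w$ and $p$ are empty. ∎

**Lemma 2.2.** *Two connected saturated subgraphs $A,A'$ of $X$ that are invariant under the same $h\neq1$ intersect.*

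*Proof.* Otherwise let $c$ be a shortest path from $A$ to $A'$. For large $n$, join the ends of $c$ to those of $h^nc$ by geodesics $\alpha\subset A$ and $\alpha'\subset A'$. The path $\alpha\,(h^nc)\,\alpha'^{-1}c^{-1}$ is reduced, so a subpath follows 97% of a cell.

If a fifth of the cell lay on $\alpha$, the cell would lie in $A$. The subpath would then lie in the geodesic $\alpha$, which is impossible. The same holds for $\alpha'$. So the subpath covers less than $\frac15+\frac12+\frac15$ of the cell, a contradiction. ∎

## 3. From local rules to relators

### Rules

Fix a finite set of *types*. A *network* is a folded graph whose edges, called *arrows*, are labelled by types. Each type $\tau$ has $2N_\tau$ *letters*, half with *displacement* $\xi=0$ and half with $\xi=1$. The *inflation* of a network replaces each arrow by parallel edges, one for each letter of its type.

A *rule* has a *pattern* $\Pi$ and vertices $y,z\in\Pi$. The pattern is a finite network that is a tree with at least one arrow. A *match* is a type-preserving map from $\Pi$ to a network, not necessarily injective. There are three kinds of rule. Each has a product at every match and a list of words called its *heads*.

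| Rule | Product | Heads |
|---|---|---|
| join | an arrow of type $\tau$ from $y$ to $z$ | the letters $e_1,e_2,\dots$ of $\tau$ |
| sprout ($z=y$) | an arrow of type $\tau$ from $y$ to a new vertex | the words $e_ie_{i+1}^{-1}$ |
| print | one edge labelled $e$ from $y$ to $z$ | the letter $e$ |

We assume that each type is produced by at most one sprouting rule. Several such rules can be merged by letting them first create an auxiliary loop.

Start with a finite network, the *seed*, and repeatedly add the products of matches. Suppose that every match is used once and the network stays folded, so that no arrow is produced twice. The inflation of the resulting network, together with the printed edges, is said to be *grown* from the seed.

Each type also has a finite set of *strands*. For each strand of its product, a rule specifies three things:

- a *source*, consisting of an arrow of $\Pi$ and a strand of that arrow;
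- a *shift* in $\{0,1\}$;
- a *paint* in $\{0,1\}$.

Each letter has one *slot* for each strand of its type, and two further *plain slots*.

### Relators

Let $\Pi\times\mathbb Z$ be the connected graph in which each arrow $a\to b$ gives edges $(a,x)\to(b,x+\xi)$ for $\xi=0,1$. The *level* of such an edge is $x$.

For a head of total displacement $\xi\in\{-1,0,1\}$, choose a walk $V$ from $(y,0)$ to $(z,\xi)$. Regard the head as another path between these vertices. The level of a head edge is the $\mathbb Z$-coordinate of its origin. Choose a closed walk $U$ at $(y,0)$ that uses all edges of $V$ and all edges with level in $[-2,2]$.

Fix an odd prime $p$ exceeding the number of strands of any type. For each rule and each of its heads, take one relator of the shape
$$U^{3pR}\,V\,(\text{head})^{-1},$$
where $R$ is large. Each position in $U^{3pR}V$ is filled with a letter of the prescribed type, displacement and orientation. Displacement then defines a homomorphism $\xi:Q\to\mathbb Z$.

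We partition the slots around each relator $r$ into *blocks*. Number the strands of each type by distinct elements of $\mathbb Z/p$. Index the copies of $U$ lexicographically by $(a,b,c)\in\{0,1,2\}\times\{1,\dots,R\}\times\mathbb Z/p$.

- For each $b,c$, each position in $U$ and each strand $j$, form a triple from the $j$-slots at that position in the copies $(a,b,c+aj)$, for $a=0,1,2$.
- Add each strand slot of $V$ to a triple with the same arrow, strand and level. Add each strand slot of the head to a triple on its source arrow and source strand, at the level of the head edge plus the shift. Use a different $b\in[0.29R,0.31R]$ for each added slot.
- Pair the plain slots so that the $i$th edge is joined to edge $i+\lfloor |r|/2\rfloor-1$, modulo $|r|$.

For large $R$ the following hold.

**(B1)** The edges of a block are at least $|r|/20$ apart.

**(B2)** No two blocks have two edges in common.

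**(B3)** At most $|r|/1000$ edges lie in blocks of size four. In all other blocks the edges are more than $0.3|r|$ apart.

**Lemma 3.1.** *Suppose each type $\tau$ is needed at no more than $KN_\tau$ non-head positions, and each letter occurs in at most $K$ heads. If $N_\tau$ is large in terms of $K$ and $L$ for the types needed at non-head positions, the letters can be chosen to make the presentation sparse.*

*Proof.* Consider the graph on $\mathcal E$ with an edge for each pair of consecutive filled positions in a relator. It suffices to keep its girth at least 5. Fill all heads first; they contribute only disjoint paths.

Now fill one relator at a time, in order around it. At each position, at least half of the permitted letters have been chosen fewer than $2K$ times. Among these, choose one at distance more than 10 from all letters already in the relator. This excludes boundedly many letters, since degrees are bounded in terms of $K$.

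No short cycle is created before the last position. The $i$th letter placed is at distance at least $\min(i,10)$ from the head, so the last position creates none either. ∎

The procedure can be carried out in two batches. For the second batch, only the types needed at its own non-head positions must be large.

**Lemma 3.2.** *In a grown graph, attach one cell for each match and each head of its rule. The resulting complex deformation retracts to the inflated seed. Every path in the inflated network that reads a full copy of $U$ in one of these relators lies on one of these cells.*

*Proof.* Add the products in order. Each cell comes with one new edge, which occurs once on its boundary. The first edge of a sprouted arrow comes with a new vertex. These are elementary expansions.

A copy of $U$ traverses the whole tree $\Pi$. Since the network is folded, a path reading it determines a match. ∎

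Every fifth of a relator contains a copy of $U$, so this lemma will let us verify saturation.

## 4. Walls

In Sections 4–6, $Q$ is a sparse presentation built as above, and every type has a strand.

A *wall* is a class of slots of $X$ under the equivalence relation generated by lying in a common block. An edge carrying a slot of $w$ is *dual* to $w$. The *carrier* $X_w$ is the union of the dual edges and the boundaries of the cells containing them. Two walls *touch* if their carriers meet.

**Lemma 4.1.**

1. *Each carrier is a convex tree of cells glued along dual edges. Any other cell meets it in at most two edges.*
2. *A connected union of at most three carriers is convex.*
3. *The carriers of distinct walls share no geodesic of length $5L$. No nontrivial element of $Q$ stabilises two distinct walls.*

*Proof.* Build the tree of cells abstractly. Along each dual edge, attach one cell for each occurrence of its letter in a relator, and continue across the other edges of the relevant block. The girth condition makes this graph folded.

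By (B1), every reduced path of length three in it contains two consecutive edges of one of its cells. So a path reading three letters of a relator follows one of these cells. The graph is therefore saturated, and it embeds convexly by Lemma 2.1. Cell boundaries are also saturated, hence convex, so they meet carriers in connected sets. This proves (1). It follows that a union of at most three carriers is saturated, which gives (2).

A geodesic of length $5L$ in a carrier passes through three successive cells, following each from one dual edge to another. If it lies in a second carrier, so do these cells. The two edges where they meet are then dual to both walls, so the walls coincide by (B2).

Finally, two carriers invariant under $h\ne1$ meet by Lemma 2.2. They then share arbitrarily long geodesics. ∎

An edge $e$ of a geodesic $\gamma$ is *good* if, for every wall dual to $e$, the path $\gamma$ is disjoint from all other edges dual to that wall. In that case $\gamma$ meets the carrier only within distance $L$ of $e$.

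**Lemma 4.2.**

1. *If $e$ is not good, then $\gamma$ runs along a cell from $e$ to a good edge that is not in the head of that cell. In particular every edge is within $L/2$ of a good edge. Whether $e$ is good depends only on the part of $\gamma$ within $L$ of $e$.*
2. *Let $w_1,w_2$ be dual to good edges at least $10L$ apart. Then they do not touch, and at most one wall touches both.*

*Proof.* By Lemma 4.1(1), an edge $e$ fails to be good exactly when $\gamma$ follows a cell $r$ from $e$ until it reaches another edge of a block containing $e$. The maximal subpath $\beta$ along this cell has length between $|r|/20$ and $|r|/2$.

By (B3), some edge $f$ within $|r|/100$ of the middle of $\beta$ lies in no block of size four of this cell. So $f$ is not in the head. If $f$ were not good, the cell witnessing this would share two consecutive edges with $\beta$, and so would be the same cell. Then $\beta$ would extend about $0.3|r|$ from $f$, which is too far. This proves (1).

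For (2), use Lemma 4.1(2). If the walls touched, their carriers would cover the segment between the two edges, contrary to goodness. The carrier of a wall touching both must contain all of that segment except a length $L$ at each end. Lemma 4.1(3) gives uniqueness. ∎

## 5. Small covers in which walls separate points

**Proposition 5.1.** *There is a constant $A$ such that, for every $g\ge1$, one can compute in time $A^g$ the coset table of a subgroup $Q_g$ of index at most $A^g$ with the following properties. Let $w_1,w_2$ be walls dual to good edges $e_1,e_2$ of a geodesic.*

*(a) If $15L\le d(e_1,e_2)\le g$, then $w_1$ and $w_2$ lie in different $Q_g$-orbits.*

*(b) If $10L\le d(e_1,e_2)\le12L$ and $h\in Q$ satisfies $hw_i\in Q_gw_i$ for $i=1,2$, then $h\in Q_g$.*

Call two walls *near* if their carriers are within distance $20L$.

**Lemma 5.2.** *There is a finite-index normal subgroup $Q'\le Q$ such that, for near walls $w_1,w_2$:*

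1. *if $w_2\in Q'w_1$, then $w_1=w_2$;*
2. *if $w_1$ touches a wall in $Q'w_2$, then it touches $w_2$;*
3. *a $Q'$-orbit containing a wall touching $w_1$ and a wall touching $w_2$ contains a wall touching both;*
4. *if $w_1\neq w_2$ and $hw_i\in Q'w_i$ for $i=1,2$, then $h\in Q'$.*

*Proof.* Let $\mathcal I$ be the Cayley graph with a cone vertex for each wall, joined to every vertex of its carrier. We first find $Q'$ such that every closed path of length at most $100L$ in $Q'\backslash\mathcal I$ has a closed lift.

Wall stabilisers act cocompactly on their carriers. By Lemma 4.1, the stabilisers $K_i$ of orbit representatives form a malnormal quasiconvex family. So $Q$ is hyperbolic relative to them [Bo]. Also, $Q$ is virtually special, hence residually finite [W1, Ag]. We use two results about quotients $\bar Q=Q/N$, where $N$ is the normal closure of subgroups $N_i\lhd K_i$.

- By Wise's Malnormal Special Quotient Theorem [W2], there are finite-index subgroups $\dot K_i\le K_i$ such that $\bar Q$ is virtually special whenever each $N_i$ has finite index in $\dot K_i$.
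- Suppose the $N_i$ avoid a large enough finite set of nontrivial elements. Then $K_i/N_i$ embeds in $\bar Q$, the map $Q\to\bar Q$ is injective on a prescribed finite set, and the inherited relative presentation has an isoperimetric constant independent of the $N_i$ [Os2, Theorem 1.1, Lemma 5.3]. By [Os1, Lemma 2.27], each isolated component of a relative cycle of bounded length is therefore the image of an element of $K_i$ of uniformly bounded length.

Choose $N_i$ to which both results apply. An embedded cycle of length at most $100L$ in $N\backslash\mathcal I$ gives a relative cycle of bounded length whose components are isolated. Lifting these components to short elements gives a short element of $N$, which must be trivial. So the cycle has a closed lift. Any short closed path decomposes into embedded cycles and backtracks, so it too has a closed lift.

The residually finite group $\bar Q$ acts properly and cocompactly on $N\backslash\mathcal I$. Take a finite-index normal subgroup whose nontrivial elements move every vertex by more than $100L$, and let $Q'$ be its preimage.

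Now join $w_1$ to $w_2$ by a short path $\rho$ in $\mathcal I$ with no interior cone vertices. All lifts of its image are $Q'$-translates of $\rho$. In cases (1)–(3), the hypothesis completes that image to a short closed path, and a closed lift gives the conclusion. In case (4), complete it with the reversed image of $h\rho$. A closed lift gives $q\in Q'$ such that $qh$ fixes both walls, so $qh=1$. ∎

*Proof of Proposition 5.1.* Let $W$ be the right-angled Coxeter group with a generator $s_w$ for each $Q'$-orbit of plain walls. Two generators commute when their orbits contain touching walls.

Assign to each edge of $X$ the product of the generators of its two plain slots. The product around a cell is trivial. Multiplying along paths from $1$ therefore defines $\theta:Q\to W$, with $\theta(qv)=\theta(q)\theta(v)$ for $q\in Q'$.

For any wall $w$, let $S(w)$ be the set of generators of the plain walls touching $w$. Then $\theta(X_w)$ lies in one coset of $W_{S(w)}$. For plain $w$, the reflection $\theta(v)s_w\theta(v)^{-1}$ is independent of $v\in X_w$. Call its fixed hyperplane in the Davis complex the *mirror* of $w$.

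We claim that *the image of a geodesic crosses the mirror of a plain wall dual to a good edge exactly once.* Starting from that edge, choose good edges at successive distances in $[10L,12L]$ until the end is within $12L$. Choose a plain wall dual to each.

By Lemma 5.2(1), the generator of each chosen wall occurs only once within distance $15L$ of its edge. By Lemmas 4.2(2) and 5.2, successive generators are distinct and do not commute, so their mirrors are disjoint. The half-spaces entered at the chosen edges are therefore nested, and the path never leaves the first one. The same argument applies backwards, proving the claim.

Let $W$ act on the lattice with basis $(\alpha_s)$ by the Tits representation. Each generator has $\ell^1$ operator norm at most 3. Choose a prime $q$ between $10^{g+2}$ and $2\cdot10^{g+2}$, and let $Q_g$ be the kernel of the action of $Q'$ modulo $q$. The bounds on index and computation time follow. Let $v_i$ be a vertex of $e_i$, and put $S_i=S(w_i)$.

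(a) Suppose $w_2\in Q_gw_1$. Then $u=\theta(v_1)^{-1}\theta(v_2)$ is congruent modulo $q$ to an element of $W_{S_1}$. So $u$ fixes each coordinate functional $\alpha_s^*$ with $s\notin S_1$, modulo $q$. Its entries are at most $9^{g+2}$ in absolute value, so this also holds over $\mathbb Z$. By Tits's theorem [Hu, 5.13], the stabiliser of $\sum_{s\notin S_1}\alpha_s^*$ is $W_{S_1}$. Hence $u\in W_{S_1}$.

Take a plain wall dual to a good edge between $e_1$ and $e_2$, at distance in $[10L,12L]$ from $e_1$. Its mirror separates $\theta(v_1)$ from $\theta(v_2)$. But its generator is not in $S_1$, by Lemmas 4.2(2) and 5.2(2). This is a contradiction.

(b) By Lemma 5.2(4), $h\in Q'$. Let $E$ be its matrix modulo $q$, and let $V_S$ be the $\mathbb F_q$-span of $\{\alpha_s:s\in S\}$. For each $i$, the matrix $E$ is also that of an element of $Q'$ stabilising $w_i$. Hence
$$\operatorname{im}(E-1)\subset\theta(v_1)V_{S_1}\cap\theta(v_2)V_{S_2}.$$

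Let $u$ be the point of $\theta(v_2)W_{S_2}$ nearest to $\theta(v_1)$. A mirror separating $\theta(v_1)$ from $u$ separates it from the whole coset. So it comes from a wall that crosses the geodesic between $v_1$ and $v_2$ and does not touch $w_2$. By Lemma 5.2(2), $u^{-1}\theta(v_1)\in W_T$ for some set $T$ disjoint from $S_2$. Therefore
$$u^{-1}\operatorname{im}(E-1)\subset V_{S_1\cup T}\cap V_{S_2}=V_{S_1\cap S_2}.$$

By Lemmas 4.2(2) and 5.2(3), $|S_1\cap S_2|\le1$. Since $E$ preserves the Tits form and roots have norm 1, it is either the identity or a reflection. Each edge contributes two reflections, so $\det E=1$. Thus $E=1$. ∎

## 6. A hyperbolic group that remembers colours

Let $C$ be the group of integers modulo some positive integer. A *colouring* of a saturated graph assigns an element of $C$ to each strand slot, subject to one condition. In every cell, the colours must be constant on each block after the paints have been subtracted from the head slots.

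A colouring is *separating* if every finite subgraph admits an $\ell$ with the following property. Any two distinct paths in that subgraph with the same geodesic label of length $\ell$ have different colours at some slot of a good edge lying at least $L$ from both ends.

**Proposition 6.1.** *There are a group $G$ and a surjection $G\to Q$ such that $G$ acts geometrically on a two-dimensional CAT(−1) complex and on a CAT(0) square complex, and the following holds. If $\Gamma$ is connected and saturated and has a separating colouring, then $H=\pi_1\bar\Gamma\le Q$ lifts to a malnormal subgroup $\Phi(H)\le G$, with $|\Phi(h)|_G\le2|h|_Q$.*

*Proof.* **The group.** For a letter $e$, let $C_e$ be the group of functions from its strands to $C$. For a relator $r=e_1^{\epsilon_1}\cdots e_n^{\epsilon_n}$, put
$$C_r=\Big(\bigoplus_i C_{e_i}\Big)\Big/\{(\epsilon_ic_i)_i: c\text{ is constant on every block}\}.$$
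Let $\iota_i:C_{e_i}\to C_r$ be the natural maps. Strand blocks have at least three edges, so these maps are injective and their images intersect pairwise trivially. Let $\omega_r$ be the class of $(-\epsilon_i\pi_i)_i$, where $\pi$ is the paint on the head and zero elsewhere.

Let $p_i$ be the prefix of $r$ ending at the origin of its $i$th edge. Define $G$ as the quotient of the free product of $F(\mathcal E)$ and all the $C_e$ and $C_r$ by the relations
$$p_i\,c\,p_i^{-1}=\iota_i(c)\quad(c\in C_{e_i}),\qquad r=\omega_r .$$
Killing the finite groups gives $Q$.

This is the fundamental group of a complex of groups over the barycentric subdivision of the presentation complex of $Q$. The local groups are trivial at the vertex, $C_e$ at edge midpoints and $C_r$ at cell centres. One flag in each cell has twisting element $\omega_r$.

Make every triangle hyperbolic, with angles $\pi/5$, $\pi/2$ and $\pi/4$ at these three kinds of point. The links in the local developments are as follows.

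- At the vertex, the link has girth at least 10, by sparseness.
- At an edge midpoint, it is complete bipartite.
- At a cell centre, a cycle of length less than 8 would have length 4. It would give a nonzero element of $\iota_i(C_{e_i})\cap\iota_{i+1}(C_{e_{i+1}})$, so there is no such cycle.

By [BH, III.$\mathcal C$.4.17], the complex of groups is developable, and $G$ acts geometrically on a CAT(−1) complex $\hat X$. There is an equivariant map $\hat X\to X$. Pairing the triangles across their vertex-to-centre edges gives a square complex whose links have girth at least 4.

**Centralisers.** We claim that if $z\in\ker(G\to Q)$ commutes with an element $x$ whose image in $Q$ is nontrivial, then $z=1$. The group $\langle x\rangle$ has finite index in its centraliser, so $z$ has finite order.

If $z\ne1$, its fixed set is a nonempty connected graph on midpoints and centres. At a fixed centre, all fixed midpoints lie over one edge of $X$, because the images of the $\iota_i$ intersect trivially. So the fixed set has bounded image in $X$. That image is invariant under the image of $x$, which is impossible.

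**The lift.** Give an edge labelled $e$ with colours $c\in C_e$ the *value* $ce\in G$, and multiply values along paths. The value of a cell boundary is $\sum\epsilon_i\iota_i(c_i)+\omega_r$, which is trivial by the colouring condition. So values define the lift $\Phi$. The length bound follows from Lemma 2.1.

**An invariant.** Let $\Delta$ be the direct sum of copies of $C$ indexed by the strand slots of $X$, modulo the signed block sums. It is a direct sum over walls. A nonzero multiple of one slot is nonzero in $\Delta$. Indeed, walls are trees, so a nonzero finite combination of block sums involves at least two slots.

Since walls are trees, $X$ also has a colouring $\mu$. Define a right action of $G$ on $\Delta\times Q$ as follows. At $(\delta,v)$, a letter $e$ subtracts the $\mu$-colours of the edge labelled $e$ at $v$, and moves to $ve$. An element of $C_e$ or $C_r$ adds itself on the corresponding edge or cell at $v$. The defining relations hold because $\mu$ is a colouring.

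**Malnormality.** Suppose $a\Phi(h')a^{-1}=\Phi(h)$ with $h\ne1$, and let $b$ be the image of $a$ in $Q$. Let $\tilde\Gamma\subset X$ be the convex subgraph from Lemma 2.1. By Lemma 2.2, $\tilde\Gamma$ and $b\tilde\Gamma$ share a vertex $v$.

Choose paths in $\Gamma$ from the base point with labels equal to $v$ and $b^{-1}v$. Let $y,y'$ be their endpoints and $\alpha,\alpha'$ their values. Then $z=\alpha^{-1}a\alpha'$ lies in $\ker(G\to Q)$. It conjugates the value of a loop at $y'$ to the value of a loop at $y$, and both loops represent $u=v^{-1}hv$ in $Q$.

If $y=y'$, the loops are homotopic. Then $z=1$ by the claim on centralisers, and $a=\alpha\alpha'^{-1}\in\Phi(H)$.

Suppose $y\ne y'$. A geodesic word for $u^n$ labels loops at $y$ and $y'$, whose values satisfy $P_nz=zP_n'$. These loops stay in a fixed finite subgraph, because $\langle u\rangle$ is quasiconvex and $\tilde\Gamma$ is convex.

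Apply both sides of the equation to $(0,1)$. The signed sum of the colour differences along the two loops equals the difference of two increments produced by $z$. So it is supported on boundedly many walls, independently of $n$. But the colouring is separating, so the colours differ at unboundedly many good edges. Each such edge contributes a nonzero term on a different wall. This is a contradiction. ∎

## 7. A graph that reproduces itself

We now specify the rules. The constants are chosen in the following order:
$$D,\quad N_0,\quad\text{the rules},\quad N,\quad Q,\quad\eta,\quad C,\quad\text{a program},\quad k_0 .$$
Here $D\ge10$ is an absolute constant, fixed in Section 8. Put
$$d=2D+2,\qquad m_k=2^{2^k},\qquad g_k=\lfloor\eta2^k\rfloor\qquad(k\ge k_0).$$
We take $k_0$ large. Finitely many factors of the form $K^{g_k}$ will appear, with $K$ depending only on $Q$ and the rules. We take $\eta>0$ so small that each is at most $m_k^{1/4}$.

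Every type has the *ordinary strands* $(j,a)$, where $0\le j\le d$ and $a\in\{*,0,1,2,3\}$. We use $D$ disjoint copies of all types and rules, called *classes*. Stage $k$ uses the class $k \bmod D$. While describing it, we write $m=m_k$.

### Clocks

The input word $I_k$ consists of the text of the program, the numbers $k_0$ and $k$, and a binary counter with $D$ fields of $2^k$ bits, all zero. Its length is $n=O(2^k)$.

A *clock* has vertices $0,\dots,T$, step arrows $i\to i+1$, and jump arrows $i\to i+n$. Each vertex has a loop whose type is its *state*. The clock starts as the part on $0,\dots,n$, with states spelling $I_k$ cyclically.

Given a jump $i\to i+n$ that ends at a non-final state, the rules sprout a step to $i+n+1$, add the jump from $i+1$, and add the new state loop. The new state is a function of the states at $i+1$ and $i+n$. We choose this function to copy the word in each lap while adding one to the counter. The state in which the top bit becomes 1 is final. Thus $m^D\le T<nm^D$.

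A state is a *$j$-tick* if a carry enters the $j$th field there. The increment itself counts as a carry into the first field, and in the initial lap we mark the start of each field as a tick. The $j$-ticks then form one residue class modulo $nm^{j-1}$. Let $b_j(i)$ count the $j$-ticks up to $i$. The *address* of $i$ is
$$(i,b_1(i),\dots,b_D(i))\bmod m .$$
Addresses are distinct. Equality of the first two coordinates forces $nm\mid i-i'$, since $n<m$. The other coordinates then force $nm^j\mid i-i'$ for $j=2,\dots,D$ in turn.

### The grid

Two clocks with disjoint types and a common initial vertex form the axes of a grid $[0,T]^2$. For $u,v\ge1$, the vertex $(u,v)$ is sprouted from $(u,v-1)$, joined by an arrow from $(u-1,v)$, and given a state loop.

Its state records the two clock states at $u$ and $v$. It also records cell $u$, at time $v$, of a one-tape Turing machine $M$ started on $I_k$. This information is determined by the states at $(u-1,v)$ and at the neighbouring vertices in row $v-1$. So finitely many rules suffice, and each arrow is produced once.

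The address $(t_1,\dots,t_d)$ of $(u,v)$ is the concatenation of the addresses of $u$ and $v$. Put $t_0=0$. An arrow has the address of its origin.

A new state loop takes each ordinary strand from the same strand of the sprouted arrow ending at its vertex. The shift on $(j,a)$ is the change in $t_j$ along that arrow, which is 0 or 1 and is determined by the new state. Every other new arrow takes its ordinary strands, with no shift, from an earlier arrow with the same origin. We include that arrow in the pattern. All these paints are zero.

### Cables

The machine $M$ works in two phases. First, as a universal machine with polynomial overhead, it runs the program. This leaves a list of *orders* on the tape. An order specifies two columns $u,u'$, a letter $e$, and a pair $(s_\lambda,c_\lambda)\in\mathbb Z/m\times C$ for each ordinary strand $\lambda$, all in unary.

Second, $M$ executes the orders one at a time, using arrows called *cables*. A cable joins two vertices in one row. Besides its ordinary strands, it has a *cargo strand* for each ordinary strand $\lambda$. Special states of $M$ trigger the following rules.

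- In the state *create*, a moving cable appears as a loop at the scanned cell. Its cargo strands all have the strand $(0,*)$ of the state loop as their source.
- A moving cable produces a cable in the next row. Its origin stays in the same column, and its terminus follows the scanned cell. Cargo strands are inherited. In the state *shift $\lambda$* or *paint $\lambda$*, cargo strand $\lambda$ receives shift 1 or paint 1.
- In the state *park $e$*, the machine stays put and the new cable is parked with label $e$. A parked cable produces a copy of itself in the next row.
- In the last row, a cable parked with label $e$ prints an edge labelled $e$. Each strand of this edge has the corresponding cargo strand as its source.

To execute an order, $M$ creates a cable at $u$, shifts it $s_\lambda$ times and paints it $c_\lambda$ times for each $\lambda$, and parks it at $u'$.

### Alphabet sizes

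The printed letters must be known before $M$ is designed. So the seed, which consists of the initial parts of the two clocks, uses separate *seed types* with $N_\tau=N_0$. Each seed arrow is copied to its working type by a chain of join rules with one-arrow patterns. Along this chain $N_\tau$ doubles at each step, until it reaches the common size $N$ of all working types.

Apply Lemma 3.1 first to the copying rules. Their constants depend only on $D$, so $N_0$ can be fixed in advance. The other rules are then fixed, and their relators can be chosen once $N$ is large. This defines the sparse presentation $Q$. It does not depend on $C$ or on the program.

### Joining the stages

Let $Y_k$ be the inflated seed of stage $k$, and let $Z_k$ be the finite graph grown from it by the rules of its class. Define right $Q$-sets
$$P_k=\mathbb Z/m_k\times(Q_{g_k}\backslash Q),\qquad\Omega_k=P_{k_0}\times\dots\times P_k,$$
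where $Q$ acts on $\mathbb Z/m_k$ through $\xi$. For a labelled graph $Z$ and a $Q$-set $P$, write $Z\times P$ for the associated cover.

The program will order the graph $Y_{k+1}\times P_{k+1}$ to be printed. Its vertices occupy consecutive columns from $m+1$ on, and its edges are taken in a fixed computable order. It is folded, so the cables keep the network folded. It has at most $m^3$ vertices and edges. We can therefore keep the machine between columns $m$ and $m^7$ during its second phase.

The printed part of $Z_k\times\Omega_k$ is $Y_{k+1}\times\Omega_{k+1}$. Gluing along these graphs gives
$$\Gamma=\bigcup_{k\ge k_0}Z_k\times\Omega_k .$$
The edges of $Z_k\times\Omega_k$ have *stage* $k$, except for the printed ones, which have stage $k+1$.

Adjacent stages use different classes, so $\Gamma$ is folded. A copy of $U$ uses only one class, so it lies in one stage. By Lemma 3.2, and because the covers come from actions of $Q$, the graph $\Gamma$ is saturated and $\bar\Gamma$ deformation retracts to the finite graph $Y_{k_0}\times\Omega_{k_0}$.

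### The colouring

Let $\mathcal W_k$ be the set of $Q_{g_k}$-orbits of walls. In Section 8 we choose functions
$$\kappa_k:\mathbb Z/m_k\times\mathcal W_k\to C .$$
For $i\le k$, a slot $\sigma$ in $Z_k\times\Omega_k$ has a coordinate $x_i\in\mathbb Z/m_i$, read at the origin of its edge, and a wall $w_i\in\mathcal W_i$. For $s\in\mathbb Z/m_k$, put
$$F_k(\sigma,s)=\sum_{i=k_0}^k\kappa_i(x_i+s,w_i).$$
This makes sense because $m_i\mid m_k$. We put $F_{k_0-1}=0$.

Define four maps $\phi_a:\mathbb Z/m_k\times\mathcal W_k\to\mathbb Z/m_{k-1}$. The map $\phi_0$ is zero. The maps $\phi_1,\phi_2$ give the two base-$m_{k-1}$ digits of the first argument. The map $\phi_3$ is an injective function of the second argument, which exists because $|\mathcal W_k|\le m_{k-1}$.

Colour a slot $\sigma$ on an edge of stage $k$ and address $t$ as follows.

| Strand | Colour |
|---|---|
| $(j,*)$ | $F_k(\sigma,t_j)$ |
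| $(j,a)$ with $a\in\{0,1,2,3\}$ | $F_{k-1}\big(\sigma,\ t_j+\phi_a(x_k+t_j,w_k)\big)$ |
| cargo, after $s$ shifts and $c$ paints | $F_k(\sigma,s)+c$ |

On an edge printed by stage $k$, the table for stage $k+1$ prescribes colours of the form $F_k(\sigma,s_\lambda)+c_\lambda$. The pair $(s_\lambda,c_\lambda)$ depends only on the edge of $Y_{k+1}\times P_{k+1}$, and can be computed from $\kappa_{k+1}$. **These are the pairs that the program puts in its orders.**

We check the colouring condition. Slots in one block lie in the same wall. The non-head slots of a block also have the same arrow, strand and level, so they have the same colour.

For a head slot with shift $\delta$, each coordinate $x_i$ of its source slots is larger by $\delta$. Meanwhile $t_j$, or the total cargo shift, is larger by $\delta$ on the head. So the colours agree, apart from the paint. For printing cells, the condition holds by the choice of orders.

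## 8. Making the colouring separating

In this section, $O(1)$ in an exponent denotes an absolute constant. In particular, it does not depend on $D$.

Put $B_k=Z_k\cup(Z_{k+1}\times P_{k+1})$, so that $B_k\times\Omega_k$ contains stages $k$ and $k+1$. Call the strands $(j,*)$ *active* on stage $k$, and the other ordinary strands *active* on stage $k+1$.

Every active slot has colour $F_k(\sigma,s)$, where the *offset* $s\in\mathbb Z/m_k$ depends only on its image in $B_k$. Every edge of these two stages has an active slot of offset zero, in strand $(0,*)$ or $(0,0)$.

Stage $k$ has more than $m^{2D}$ vertices, too many for the preceding stage to inspect. The next lemma says that each single strand sees far less.

**Lemma 8.1.** *Without knowing the functions $\kappa_i$, one can compute in time $m^{O(1)}$ a list $\mathcal L_k\subset(\mathbb Z/m)^{g_k}$, containing zero, with the following property. Take a path of length $g_k$ in $B_k$ that contains an edge of stage $k$, and an ordinary strand. Then some member of $\mathcal L_k$ gives the offsets of that strand at all edges where it is active.*

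*Proof.* Write $g=g_k$. First suppose the path contains no cable edge and no edge of stage $k+1$. From one edge to the next, $t_j$ changes by a sum of two elements of $\{0,\pm1,\pm n\}$. This gives at most $25^gm$ sequences.

Otherwise the path avoids the axes of stage $k$, since cables and printed edges are attached where both coordinates are at least $m$. So its row changes by at most one at each step. Its excursions into stage $k+1$ leave from and return to the last row. The row coordinates of the addresses can therefore be listed as before.

The excursions stay within distance $g$ of the printed graph. This neighbourhood contains no cables of stage $k+1$. It has size $m^{O(1)}$ and can be constructed directly from $I_{k+1}$. To find all remaining offsets, it suffices to list the possible sequences of columns and of edges in this neighbourhood.

The path stays within $2g+1$ consecutive rows. The cables in the lowest row are determined by the number of completed orders, the scanned cell, and whether a moving cable is present. There are $m^{O(1)}$ possibilities. For each further row there are boundedly many possibilities: the move of the machine, and whether it creates or parks a cable. Given the cables, the path has $m^{O(1)}$ possible starting columns or starting vertices in the neighbourhood, and boundedly many choices at each step. ∎

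### Tests

Put $r_k=\lfloor g_k/(250L(d+1))\rfloor$. Consider a word $\gamma$ of length $g_k$, a set $\Sigma$ of $r_k$ ordinary slots on it, a starting point $\omega\in\Omega_k$, and $s\in\mathcal L_k$.

Reading $\gamma$ from $\omega$, with offsets $s$, gives each $\sigma\in\Sigma$ a *name* $(x_k+s,w_k)$ and a *result* $F_k(\sigma,s)$. Assume that the names are distinct. A *test of level $k$* compares these results with one of the following.

**(T1)** The results for another pair $(\omega',s')$, whose names are also distinct, and whose name at each $\sigma\in\Sigma$ differs from the first name there.

**(T2)** The colours along a path labelled $\gamma$ in the stages at most $k+1-D$ of $\Gamma$.

A test is *passed* if the two sequences differ at some slot of $\Sigma$.

**Lemma 8.2.** *If $|C|$ is large enough, then, given the earlier functions, one can compute in time $m^{O(1)}$ a function $\kappa_k$ that passes all tests of level $k$.*

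*Proof.* We have $|\Omega_k|\le m^3$. Stage $l$ has size at most $m_l^{2D+6}$, so the stages in (T2) have total size at most $m$. They can be constructed by applying the rules. With Lemma 8.1, all tests can therefore be listed in time $m^{O(1)}$.

Choose the values of $\kappa_k$ independently and uniformly. In any test, each slot shares a name with at most two other slots. So we can select at least $r_k/3$ slots whose names are all different.

At a selected slot, equality prescribes either one value of $\kappa_k$ or the difference of two values. All selected equalities thus hold with probability at most $|C|^{-r_k/3}$. Since $r_k$ is at least a fixed positive multiple of $\log m$, a large fixed $|C|$ makes the expected number of these events less than one.

Now fix the values of $\kappa_k$ one at a time, never increasing the conditional expectation (the method of conditional expectations [AS]). The conditional probabilities are explicit products, so this takes time $m^{O(1)}$. At the end none of the events occurs. ∎

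On input $I_k$, the program computes $\kappa_{k_0},\dots,\kappa_{k+1}$ by Lemma 8.2 and writes the orders. It reads its own text from $I_k$ when it needs other input words.

Including both phases, $M$ runs for at most $Km^e$ steps. Here $e$ is absolute, and $K$ is independent of $k$ and $k_0$. **Choose $D>e$.** For large $k_0$, the run then fits in the grid. Stage $k$ constructs in full only stages of index at most $k+2-D$. By induction on $k$, every stage behaves as described.

**Proposition 8.3.** *The colouring of $\Gamma$ is separating.*

*Proof.* Given a finite subgraph, let $\ell$ be the largest $g_k$ over the stages it meets. Take distinct paths $\gamma,\gamma'$ in it with the same geodesic label of length $\ell$. Since $\Gamma$ is folded, they are at different vertices at all times.

The difference between their stages is divisible by $D$ and changes by at most two at each step. So it is constant. Suppose $\gamma$ is not the lower path, and let $k$ be its least stage. Restrict both paths to a window of length $g_k$ in which $\gamma$ has an edge of stage $k$. There, $\gamma$ lies in stages $k$ and $k+1$.

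Cut the window into segments of length $50L$. We will choose a slot on a good edge in the middle $30L$ of each segment. By Proposition 5.1(a), the chosen slots have distinct names along each path.

*Case 1: the stages differ.* Choose active slots of offset zero. The path $\gamma'$ lies in stages at most $k+1-D$, so (T2) gives a difference of colours.

In the remaining cases the stages agree. Let $\omega,\omega'\in\Omega_k$ be the coordinates at the start of the window.

*Case 2: $\omega\ne\omega'$.* Let $i$ be the largest index at which they differ, and use only the first $g_i$ edges. Each segment contains a good edge whose active slot of offset zero has different names of level $i$ on the two paths. If the coordinates $x_i$ differ, any good edge will do. Otherwise the cosets differ, and by Proposition 5.1(b) one of any two good edges at distance in $[10L,12L]$ will do.

By (T1) at level $i$, the values of $F_i$ differ at one of these slots. The terms of $F_k$ with index greater than $i$ agree. So the colours differ.

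*Case 3: $\omega=\omega'$.* The projections to $B_k$ are at different vertices at all times. We find in each segment a good edge with an active slot whose two offsets differ.

Suppose the middle $20L$ contains an edge of stage $k$. By Lemma 4.2(1) and the minimality of $k$, there is a good edge of stage $k$ within distance $L/2$. Its two projections have different origins, hence different addresses. So some strand $(j,*)$ has different offsets.

Otherwise the middle $20L$ lies in stage $k+1$. If the cosets of $Q_{g_{k+1}}$ differ, Proposition 5.1(b) gives a good edge on which strand $(0,3)$ has different walls $w_{k+1}$, hence different offsets. If the cosets agree, then at any good edge $x_{k+1}+t_j$ differs for some $j$. In that case the offsets of $(j,0)$, $(j,1)$ and $(j,2)$ cannot all agree.

There are $5(d+1)$ ordinary strands, so at least $r_k$ of the chosen slots lie in one strand. By Lemma 8.1, their offsets on the two paths come from members of $\mathcal L_k$. Now (T1) gives a difference of colours. ∎

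## 9. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Let $\Gamma^0$ be a component of $\Gamma$ and put $H=\pi_1\bar\Gamma^0$. This group is free of finite rank, and it embeds in $Q$ by Lemma 2.1.

The graph $\Gamma^0$ meets every stage. So some letter $e$, belonging to a state loop, has the property that at infinitely many vertices of $\Gamma^0$ a positive power of $e$ labels a loop. These vertices represent distinct cosets of $H$, and at any finite number of them a common power labels a loop. Hence $H$ has infinite height in $Q$. By [GMRS], it is distorted in $Q$.

By Propositions 6.1 and 8.3, $\Phi(H)$ is malnormal in $G$. It is distorted because $|\Phi(h)|_G\le2|h|_Q$.

Finally, $G$ is hyperbolic and acts geometrically on a CAT(0) square complex, so it is virtually special [Ag]. Replace $G$ by a torsion-free subgroup of finite index, and $\Phi(H)$ by its intersection with that subgroup. ∎

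*Proof of Corollary B.* Take $H\le G$ as in Theorem A, and let $B$ be the given group. It contains a malnormal quasiconvex free subgroup of the same rank as $H$ [K2, DR1], which we identify with $H$.

The group $B$ is hyperbolic relative to $H$ [Bo]. So $G*_HB$ is hyperbolic relative to $G$ [Da, Theorem 0.1], and is therefore hyperbolic. It is torsion-free because its factors are.

An element fixing two $B$-vertices of the Bass–Serre tree fixes two edges at a $G$-vertex, so it is trivial. Thus $B$ is malnormal. It is distorted because $H$ is undistorted in $B$ and distorted in $G$. ∎

## 10. Proof of Theorem C

This section uses only Sections 2 and 3, with no strands. The letter $K$ denotes various constants.

First modify the machine. The new machine stores its input on a separate track. It repeatedly erases its work track and runs the old machine within the current tape. It accepts if the old machine halts. If it runs out of room, it lengthens the tape by one cell and starts again.

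From any configuration, the computation is an honest simulation after the first lengthening. So the greatest space used in an accepting computation from a configuration of length at most $n$ is $\simeq\mathrm{sp}(n)$.

**The graph.** Write configurations as words with end markers and one state letter. They form a regular language. The instructions are replacements $\iota:\ell\to r$ involving the state letter.

Grow two copies of the tree of prefixes of configurations. They have a common root, disjoint types, and vertices $u^+$ and $u^-$. A loop at each vertex records the state of an automaton that recognises configurations and accepting configurations. Further rules add the following.

- In each copy, an arrow from $u\ell v$ to $urv$ for each instruction, whenever both words are prefixes. It is produced from the tree when $v$ is empty, and otherwise from the arrow with $v$ one letter shorter.
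- An arrow $u^+\to u^-$ for each prefix, produced inductively in the same way.
- For each step $c\to c'$ by instruction $\iota$, printed edges $c^\pm\to c'^\pm$, both labelled by a new letter $f_\iota$.
- For each accepting configuration $c$, printed edges $c^+\to c^-$ and $c^-\to c^-$, both labelled by a new letter $f_0$.

By Lemma 3.2, the complex retracts to a finite rose. Now fold the printed edges, working backwards from the accepting configurations. By determinism, each fold identifies two edges with a common terminus and distinct origins. It is therefore a homotopy equivalence.

In the resulting graph $\Gamma$, we have $c^+=c^-$ exactly when the computation from $c$ accepts. No new matches arise, because the two sides have disjoint types. So $\Gamma$ is saturated, and $H=\pi_1\bar\Gamma$ is a free subgroup of $Q$ of finite rank.

Let $p_v$ be the tree path to $v$ that uses the first letter of each arrow, and put $z_c=p_{c^+}p_{c^-}^{-1}$. By Lemma 2.1, $z_c\in H$ exactly when the computation from $c$ accepts. This gives the reduction of the halting problem.

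**Upper bound.** The *height* of a vertex is the length of its prefix. An edge $e:v\to v'$ at height at most $t$ is produced in $O(t)$ rounds. So $p_vep_{v'}^{-1}$ has $H$-length at most $K^{t+1}$.

An accepting computation in space $t$ has at most $K^t$ steps. The element $z_c$ is a product of two such edge elements for each step, and two more at the end. Hence $|z_c|_H\le K^t$.

By Lemma 2.1, an element of $H$ of $Q$-length $n$ is a loop of length $n$ in $\Gamma$, at heights at most $Kn$. It is therefore a product of $n$ edge elements and at most $n$ elements $z_c^{\pm1}$ with $|c|\le Kn$. Thus $\log\mathrm{Dist}_H^Q\preceq\mathrm{sp}$.

**Lower bound.** Suppose $|z_c|_H=s$. Compose the loop $z_c$ with the inverse of its representative in the rose. Contract the result by free reductions and by replacing 97% of a cell with its complement.

Give an edge at height $t$ the weight $\vartheta^t$. If $\vartheta>1$ is close enough to 1, these moves never increase the total weight. So the whole homotopy stays at heights at most $t=K(|c|+\log s)$.

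Suppose the computation from $c$ reaches a configuration longer than $t$. Let $E$ be the set of configurations connected to $c$ by steps, in either direction, among configurations of length at most $t$. By determinism, $E$ contains no accepting configuration.

Before folding, take the coboundary of the indicator function of $\{u^-:u\in E\}$. It vanishes on all printed edges at heights at most $t$. So it descends to a cocycle on that part of $\bar\Gamma$. This cocycle is nonzero on $z_c$ and zero on the rose, which contradicts the existence of the homotopy. Hence $\mathrm{sp}\preceq\log\mathrm{Dist}_H^Q$.

Finally, if $f$ is superadditive then $Kf(n)\le f(Kn)$ for positive integers $K$. If also $f(n)/n\to\infty$, the linear error terms are absorbed. So $\mathrm{sp}\simeq f$ gives $\mathrm{Dist}_H^Q\simeq2^f$. ∎
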